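# On the antipode of noetherian and twisted Hopf algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2006, Skryabin conjectured that the antipode of a noetherian Hopf algebra is bijective. In this paper we prove this conjecture over any field, assuming the noetherian condition on one side only. The proof covers Hopf algebras satisfying a polynomial identity, and it works in braided tensor categories. Hence the braided Connes–Moscovici construction applies to every noetherian Hopf algebra. We also show that the order of the antipode of a finite-dimensional complex Hopf algebra is not invariant under Drinfeld twists, which answers a question studied by Negron and Ng.

## 1. Introduction

Connes and Moscovici [CM] built the cyclic cohomology of a Hopf algebra $H$ from operators $\tau_n$ on $H^{\otimes n}$, the first of which is a twisted form of the antipode $S$. Khalkhali and Pourkia [KP] extended these operators to braided categories, and Bartulović [Ba] computed their powers. His formulas reduce $\tau_n^{\,n+1}$ to $S^2$, the braiding and the modular pair. Two basic questions about $\tau_n$ are therefore questions about $S$: when is it invertible, and what does its order depend on?

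Invertibility of $S$ is part of the definition of a Hopf algebra in [Ba]. It is automatic in finite dimension, by Larson and Sweedler [LS], but fails in general, by Takeuchi [Ta]. Skryabin [Sk1] proved that the antipode of a noetherian Hopf algebra is injective, and that it is bijective if the algebra is also semiprime, or affine and PI. He conjectured that it is always bijective (see also [Go]). Further cases are due to Lü, Oh, Wang and Yu [LOWY], for Artin–Schelter Gorenstein Hopf algebras, and to Skryabin [Sk2], for residually finite-dimensional ones.

Our first main result proves the conjecture (Theorem 2 and Corollary 3). The argument regards $H/S(H)$ as an $H$-module $X$ and uses that $H\otimes X$ is free. If $X\neq0$, this produces an injective $H$-linear map $H^{n+1}\to H^n$, which cannot exist over a noetherian ring. No quotient ring or homological hypothesis is needed.

The second question has mainly been studied for finite-dimensional complex Hopf algebras. A *gauge invariant* is a quantity unchanged by Drinfeld twists. Kashina, Montgomery and Ng [KMN] proved that $\operatorname{Tr}(S)$ is one. Negron and Ng [NN] considered whether the order of $S$ and all traces $\operatorname{Tr}(S^n)$ are gauge invariants, and proved this for Hopf algebras with the Chevalley property.

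Our second main result shows that the answer is negative in general (Theorem 6). The twist we use is an odd reflection. Khoroshkin and Tolstoy [KT] showed that such reflections of quantum supergroups are implemented by twists. The point here is their effect on $S^2$.

The paper is organized as follows. Section 2 fixes the setting. Sections 3 and 4 state the results and their corollaries. Sections 5 and 6 contain the proofs of Theorems 2 and 6. Throughout, $\Bbbk$ is a field.

## 2. Preliminaries on braided Hopf algebras

### 2.1. Conventions

Let $\mathcal B$ be the ind-completion of a braided tensor category over $\Bbbk$ in the sense of [EGNO], with unit $\mathbb 1$ and braiding $c$. Objects of finite length are called *finite*. We use three facts:

- the tensor product is exact and preserves directed unions;
- every object is the directed union of its finite subobjects;
- a finite subobject of a directed union lies in one of its terms.

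The main example is the category $\mathrm{Vect}_\Bbbk$ of all vector spaces. In that case we also give the formulas in Sweedler notation.

### 2.2. Hopf algebras and modules

A *Hopf algebra* in $\mathcal B$ is a bialgebra $(H,m,u,\Delta,\varepsilon)$ with a morphism $S$ such that
$$m(S\otimes \mathrm{id})\Delta=u\varepsilon=m(\mathrm{id}\otimes S)\Delta .$$
We do **not** assume that $S$ is invertible. One always has
$$Sm=m\,c_{H,H}(S\otimes S),\qquad \Delta S=c_{H,H}(S\otimes S)\Delta,\qquad Su=u,\qquad \varepsilon S=\varepsilon. \tag{1}$$

The tensor product of left modules $(Y,r_Y)$ and $(X,r_X)$ carries the diagonal action
$$(r_Y\otimes r_X)(\mathrm{id}_H\otimes c_{H,Y}\otimes \mathrm{id}_X)(\Delta\otimes \mathrm{id}_{Y\otimes X}).$$

A *left coideal* is a subobject $N\subseteq H$ with $\Delta(N)\subseteq H\otimes N$. The object $H$ is the directed union of its finite left coideals. Indeed, if $V\subseteq H$ is finite, then $\Delta(V)\subseteq H\otimes U$ for some finite $U\subseteq H$, and $\Delta^{-1}(H\otimes U)$ is a left coideal between $V$ and $U$. The same holds for right coideals.

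### 2.3. Finiteness conditions

We call $H$ *right noetherian* if the free right module $V\otimes H$ is noetherian for every finite $V$. For $\mathrm{Vect}_\Bbbk$ this is the usual notion. We consider two weaker conditions.

- **(F1)** For finite $V$, every epimorphism of right $H$-modules $V\otimes H\to V\otimes H$ is an isomorphism.
- **(F2)** For finite $V$ and finite $U\ne0$, there is no monomorphism of right $H$-modules $(V\oplus U)\otimes H\to V\otimes H$.

For $\mathrm{Vect}_\Bbbk$, these are weak finiteness and the strong rank condition.

**Lemma 1.** *A right noetherian Hopf algebra in $\mathcal B$ satisfies* (F1) *and* (F2)*. If $\mathcal B=\mathrm{Vect}_\Bbbk$, then:*

(a) *both conditions hold if $H$ has finite right uniform dimension;*

(b) (F2) *holds if all finitely generated subalgebras of $H$ have subexponential growth;*

(c) *both conditions hold if $H$ satisfies a polynomial identity.*

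*Proof.* A surjective endomorphism of a noetherian module is injective, which gives (F1). A monomorphism as in (F2) gives an injective endomorphism $f$ of $M=V\otimes H$ and a nonzero submodule $L$ with $L\cap f(M)=0$. The sum $L+f(L)+f^2(L)+\cdots$ is then direct, so $M$ is not noetherian.

(a) The same argument gives (F2). A surjective endomorphism of $H^n$ with kernel $K$ splits, so $H^n\cong H^n\oplus K$. Comparing uniform dimensions gives $K=0$.

(b) Suppose that $H^{n+1}\to H^n$ is injective. Let $C$ be the span of $1$ and the entries of its matrix. Then $(n+1)\dim C^r\le n\dim C^{r+1}$ for all $r$, so the subalgebra generated by $C$ has exponential growth.

(c) Finitely generated PI algebras have polynomial growth, and $M_n(H)$ is PI (see [Ro]). Hence (F2) follows from (b). If $ab=1\neq ba$ in $M_n(H)$, then the elements $b^i(1-ba)a^j$, for $i,j\ge 0$, form an infinite system of nonzero matrix units. This is impossible in a PI algebra, which proves (F1). ∎

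### 2.4. Drinfeld twists

Let $H$ be a Hopf algebra in $\mathrm{Vect}_\Bbbk$. A *twist* is an invertible counital element $J=J^{(1)}\otimes J^{(2)}\in H\otimes H$ such that
$$(J\otimes1)(\Delta\otimes \mathrm{id})(J)=(1\otimes J)(\mathrm{id}\otimes\Delta)(J).$$
The Hopf algebra $H^J$ has the multiplication of $H$ and the comultiplication $J\Delta(\cdot)J^{-1}$. Its antipode is $S_J=QS(\cdot)Q^{-1}$, where $Q=J^{(1)}S(J^{(2)})$. Writing $\operatorname{Ad}(a)$ for conjugation by $a$, we obtain
$$S_J^2=\operatorname{Ad}\big(Q\,S(Q)^{-1}\big)\circ S^2. \tag{2}$$

## 3. Invertibility of the antipode

**Theorem 2.** *Let $H$ be a Hopf algebra in $\mathcal B$.*

(a) *If $H$ satisfies* (F1)*, then $S$ is a monomorphism.*

(b) *If $H$ satisfies* (F2) *and $S$ is a monomorphism, then $S$ is an isomorphism.*

*In particular, the antipode of a right noetherian Hopf algebra in $\mathcal B$ is an isomorphism.*

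For vector spaces, part (a) is due to Skryabin [Sk1]. Part (b) is the new statement. We prove both in Section 5.

**Corollary 3.** *The antipode of a Hopf algebra $H$ over a field is bijective in each of the following cases:*

(a) *$H$ is left or right noetherian;*

(b) *$H$ has finite left or right uniform dimension;*

(c) *$H$ satisfies a polynomial identity.*

*In particular, a Hopf algebra over a field is left noetherian if and only if it is right noetherian.*

*Proof.* The right-hand cases and (c) follow from Lemma 1 and Theorem 2. For the left-hand cases, apply these to $H^{\mathrm{op,cop}}$, which is a Hopf algebra with the same antipode. A bijective antipode is an algebra anti-automorphism, which gives the last claim. ∎

**Corollary 4.** *If the antipode of a Hopf algebra over a field is injective but not surjective, then some finitely generated subalgebra has exponential growth.*

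*Proof.* By Theorem 2(b), condition (F2) fails. Now use the proof of Lemma 1(b). ∎

Recall that a *modular pair* $(\delta,\sigma)$ for $H$ consists of an algebra morphism $\delta\colon H\to\mathbb 1$ and a coalgebra morphism $\sigma\colon\mathbb 1\to H$ with $\delta\sigma=\mathrm{id}_{\mathbb 1}$.

**Corollary 5.** *Let $H$ be a right noetherian bialgebra in $\mathcal B$ that admits an antipode. For every modular pair $(\delta,\sigma)$, the operators $\tau_n(\delta,\sigma)$ of* [KP, Ba] *are invertible, and $\mathbf{CM}_\bullet(H,\delta,\sigma)$ is a paracocyclic object in $\mathcal B$.*

*Proof.* By Theorem 2, $H$ is a Hopf algebra in the sense of [Ba], so the construction given there applies. By [Ba, Theorem 2], $\tau_n(\delta,\sigma)^{n+1}$ is built from $S^2$, braidings, and the automorphisms induced by $\delta$ and $\sigma$. It is therefore invertible. ∎

**Remark.** Some finiteness is needed in both parts of Theorem 2. The antipode can be injective without being surjective [Ta, Ni], and surjective without being injective [Sc]. We make no claim about the stronger conjecture of Brown and Goodearl that noetherian Hopf algebras are Gorenstein.

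## 4. The order of the antipode under twisting

In this section $\Bbbk=\mathbb C$.

**Theorem 6.** *For every integer $k\geq2$, there are a Hopf algebra $D$ of dimension $16(2k)^6$ and a twist $J$ for $D$ such that $S$ has order $4$ and $S_J$ has order $4k$. Moreover, for every integer $n$ not divisible by $k$,*
$$\operatorname{Tr}(S^{4n})=\dim D\qquad\text{and}\qquad \operatorname{Tr}(S_J^{4n})=0 .$$

We prove Theorem 6 in Section 6.

**Corollary 7.** *Neither the order of $S$, nor the order of $S^2$, nor $\operatorname{Tr}(S^{4n})$ for any $n\ne0$, is a gauge invariant of finite-dimensional Hopf algebras. No function of the order of $S$ bounds the order of $S_J$.*

*Proof.* Take $k$ large in Theorem 6. ∎

For vector spaces, [Ba, Theorem 2] gives $\tau_n(\varepsilon,u)^{n+1}=(S^2)^{\otimes n}$. We obtain the following.

**Corollary 8.** *Let $D$ and $J$ be as in Theorem 6. The identities $\tau_n(\varepsilon,u)^{r(n+1)}=\mathrm{id}$ hold for all $n$ in $\mathbf{CM}_\bullet(D,\varepsilon,u)$ if and only if $2$ divides $r$. They hold for all $n$ in $\mathbf{CM}_\bullet(D^J,\varepsilon,u)$ if and only if $2k$ divides $r$.*

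## 5. Proof of Theorem 2

Section 5.1 proves part (a). Section 5.2 introduces a family of operators on modules, which Section 5.3 uses to prove part (b).

### 5.1. Proof of part (a)

Let $N\subseteq H$ be a finite right coideal, and put $N'=N\cap\ker S$. Consider the endomorphism
$$\omega=(\mathrm{id}_N\otimes m)(\mathrm{id}_N\otimes S\otimes \mathrm{id}_H)(\Delta\otimes \mathrm{id}_H)$$
of the right module $N\otimes H$. In Sweedler notation, $\omega(n\otimes y)=n_1\otimes S(n_2)y$. By the antipode axiom, $\omega$ is invertible, with inverse $(\mathrm{id}_N\otimes m)(\Delta\otimes \mathrm{id}_H)$.

By (1), the morphism $(S\otimes S)\Delta=c_{H,H}^{-1}\Delta S$ vanishes on $N'$. Since the tensor product is exact, $(\mathrm{id}\otimes S)\Delta$ maps $N'$ into $N'\otimes H$. Thus $\omega$ preserves $N'\otimes H$.

The induced endomorphism of $(N/N')\otimes H$ is an epimorphism, hence an isomorphism by (F1). It follows that $\omega^{-1}$ also preserves $N'\otimes H$. Composing $\omega^{-1}$ with $\mathrm{id}_{N'}\otimes u$ gives $\Delta(N')\subseteq N'\otimes H$.

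Now $\varepsilon=\varepsilon S$ vanishes on $N'$, so $N'=(\varepsilon\otimes \mathrm{id})\Delta(N')=0$. As $H$ is the directed union of its finite right coideals, $\ker S=0$. ∎

### 5.2. Operators attached to a left coideal

Fix a finite left coideal $N\subseteq H$. Let $\gamma\colon N\to H\otimes N$ be the restriction of $\Delta$, and put
$$e=c_{N,H}^{-1}\gamma\colon N\to N\otimes H .$$
For a left module $(Y,r_Y)$, define
$$t_Y=(\mathrm{id}_N\otimes r_Y)(e\otimes \mathrm{id}_Y)\colon N\otimes Y\to N\otimes Y .$$
In Sweedler notation, $t_Y(n\otimes y)=n_2\otimes n_1y$. The operator $t_Y$ is natural in $Y$. For the regular module $Y=H$, it is right $H$-linear.

Coassociativity and naturality of the braiding give
$$(\mathrm{id}_N\otimes\Delta)e=(c_{N,H}^{-1}\otimes \mathrm{id}_H)(\mathrm{id}_H\otimes e)\gamma, \tag{3}$$
$$c_{N,Y}\,t_Y=(r_Y\otimes \mathrm{id}_N)(\mathrm{id}_H\otimes c_{N,Y})(\gamma\otimes \mathrm{id}_Y). \tag{4}$$

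**Lemma 9.** *For left modules $Y$ and $X$, we have*
$$t_{Y\otimes X}=\tilde t_X\,(t_Y\otimes \mathrm{id}_X),\qquad\text{where}\qquad \tilde t_X=(c_{N,Y}^{-1}\otimes \mathrm{id}_X)(\mathrm{id}_Y\otimes t_X)(c_{N,Y}\otimes \mathrm{id}_X).$$

*Proof.* For vector spaces, both sides send $n\otimes y\otimes x$ to $n_3\otimes n_1y\otimes n_2x$. In general,
$$\begin{aligned}
&(c_{N,Y}^{-1}\otimes \mathrm{id}_H)(\mathrm{id}_Y\otimes e)\,c_{N,Y}\,t_Y\\
&\quad\overset{(i)}{=}(c_{N,Y}^{-1}\otimes \mathrm{id}_H)(r_Y\otimes \mathrm{id}_{N\otimes H})(\mathrm{id}_H\otimes c_{N\otimes H,Y})\big((\mathrm{id}_H\otimes e)\gamma\otimes \mathrm{id}_Y\big)\\
&\quad\overset{(ii)}{=}(\mathrm{id}_N\otimes r_Y\otimes \mathrm{id}_H)(c_{N,H}^{-1}\otimes c_{H,Y})\big((\mathrm{id}_H\otimes e)\gamma\otimes \mathrm{id}_Y\big)\\
&\quad\overset{(iii)}{=}(\mathrm{id}_N\otimes r_Y\otimes \mathrm{id}_H)(\mathrm{id}_{N\otimes H}\otimes c_{H,Y})\big((\mathrm{id}_N\otimes\Delta)e\otimes \mathrm{id}_Y\big).
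\end{aligned}$$
Here $(i)$ uses (4) and naturality of the braiding with respect to $e$. Step $(ii)$ uses naturality with respect to $r_Y$ and the hexagon axioms, and $(iii)$ uses (3). Tensoring with $\mathrm{id}_X$ and applying $r_X$ to the last two factors gives the lemma. ∎

**Lemma 10.** *If $t_H$ is a monomorphism, then so is $t_{H\otimes X}$ for every left module $X$.*

*Proof.* The morphism $(\mathrm{id}_H\otimes r_X)(\Delta\otimes \mathrm{id}_X)$ is $H$-linear from $H\otimes X$ with the action $m\otimes \mathrm{id}_X$ to $H\otimes X$ with the diagonal action. It is invertible, with inverse $(\mathrm{id}_H\otimes r_X)((\mathrm{id}_H\otimes S)\Delta\otimes \mathrm{id}_X)$. For vector spaces these two maps are $h\otimes x\mapsto h_1\otimes h_2x$ and $h\otimes x\mapsto h_1\otimes S(h_2)x$. By naturality, $t_{H\otimes X}$ is conjugate to $t_H\otimes \mathrm{id}_X$. ∎

The next lemma is the key step.

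**Lemma 11.** *Assume that $H$ satisfies* (F2) *and that $t_H$ is a monomorphism. Then $t_X$ is a monomorphism for every left module $X$.*

*Proof.* Suppose that $\ker t_X\ne0$. Choose a nonzero finite subobject $K\subseteq\ker t_X$ and a finite subobject $X_0\subseteq X$ with $K\subseteq N\otimes X_0$. The subobject $X_0$ need not be a submodule. Define
$$\Phi\colon (N\otimes H\otimes X_0)\oplus(H\otimes K)\longrightarrow N\otimes H\otimes X_0$$
as follows. Its first component is $\Phi_1=t_H\otimes \mathrm{id}_{X_0}$. Its second component $\Phi_2$ is the inclusion $H\otimes K\subseteq H\otimes N\otimes X_0$ followed by $c_{N,H}^{-1}\otimes \mathrm{id}_{X_0}$.

We claim that $\Phi$ is a monomorphism. View its target inside $N\otimes H\otimes X$ and apply the operator $\tilde t_X$ of Lemma 9, with $Y=H$. Then $\tilde t_X\Phi_2=0$, because $t_X$ vanishes on $K$. By Lemma 9, $\tilde t_X\Phi_1$ is a restriction of $t_{H\otimes X}$, so it is a monomorphism by Lemma 10. Hence $\ker\Phi$ lies in the second summand. Since $\Phi_2$ is a monomorphism, $\ker\Phi=0$.

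For objects $P$ and $P'$, let $H$ act on $P\otimes H\otimes P'$ from the right by
$$(\mathrm{id}_P\otimes m\otimes \mathrm{id}_{P'})(\mathrm{id}_{P\otimes H}\otimes c_{P',H}).$$
For vector spaces, this is right multiplication in the factor $H$. The morphism $\mathrm{id}_P\otimes c_{P',H}$ identifies the free module $P\otimes P'\otimes H$ with this module.

The component $\Phi_1$ is $H$-linear because $t_H$ is. The component $\Phi_2$ is $H$-linear because, under these identifications, it becomes the inclusion $K\otimes H\subseteq N\otimes X_0\otimes H$. Thus $\Phi$ is a monomorphism of right $H$-modules
$$\big((N\otimes X_0)\oplus K\big)\otimes H\longrightarrow (N\otimes X_0)\otimes H ,$$
which contradicts (F2). ∎

### 5.3. Proof of part (b)

Let $H^S$ denote the object $H$ with the left action $m\,c_{H,H}(S\otimes \mathrm{id}_H)$. For vector spaces this is $h\cdot y=yS(h)$. By (1), $H^S$ is a module and $S\colon H\to H^S$ is a module morphism. Since $S$ is a monomorphism, we have an exact sequence of left modules
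$$0\longrightarrow H\overset{S}{\longrightarrow}H^S\longrightarrow X\longrightarrow0,\qquad X=H^S/S(H). \tag{5}$$

Let $N$ be a finite left coideal. By (4) and naturality of the braiding,
$$c_{N,H}\;t_{H^S}\;c_{N,H}^{-1}=(m\otimes \mathrm{id}_N)(\mathrm{id}_H\otimes S\otimes \mathrm{id}_N)(\mathrm{id}_H\otimes\gamma).$$
The right-hand side is invertible, with inverse $(m\otimes \mathrm{id}_N)(\mathrm{id}_H\otimes\gamma)$. Hence $t_{H^S}$ is invertible and
$$t_{H^S}^{-1}(\mathrm{id}_N\otimes u)=e. \tag{6}$$
For vector spaces, $t_{H^S}(n\otimes y)=n_2\otimes yS(n_1)$ and $t_{H^S}^{-1}(n\otimes y)=n_2\otimes yn_1$.

Tensor (5) with $N$ and apply the snake lemma to $t_H$, $t_{H^S}$ and $t_X$. Since $t_{H^S}$ is invertible,
$$\ker t_H=0\qquad\text{and}\qquad\operatorname{coker}t_H\cong\ker t_X .$$
By Lemma 11, $\ker t_X=0$. So $t_H$ is an isomorphism, and therefore $t_{H^S}^{-1}$ preserves $N\otimes S(H)$.

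Since $u=Su$, equation (6) now shows that $e(N)\subseteq N\otimes S(H)$. The composite $(\varepsilon\otimes \mathrm{id}_H)e$ is the inclusion of $N$ into $H$, so $N\subseteq S(H)$. This holds for every finite left coideal $N$. Hence $S(H)=H$, and $S$ is an isomorphism.

The last assertion of Theorem 2 follows from (a), (b) and Lemma 1. ∎

## 6. Proof of Theorem 6

### 6.1. Twisting by the $R$-matrix of a Hopf subalgebra

Let $(A,R)$ be a quasitriangular Hopf algebra, with Drinfeld element $\mathbf u=S(R^{(2)})R^{(1)}$. We use the following results from [Dr, KR].

- The element $\ell=\mathbf u\,S(\mathbf u)^{-1}$ is grouplike, and $S^2(\mathbf u)=\mathbf u$.
- If $A$ is the Drinfeld double of a finite-dimensional Hopf algebra $E$, then $\ell=\alpha^{\pm1}a^{\pm1}$, where $a\in E$ and $\alpha\in E^*$ are the distinguished grouplike elements.

The two signs depend on conventions and will play no role.

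**Lemma 12.** *Suppose that $A$ is a Hopf subalgebra of a Hopf algebra $D$. Then $J=R$ is a twist for $D$, and $S_J^2=\operatorname{Ad}(\ell^{-1})\circ S^2$.*

*Proof.* The Yang–Baxter equation gives
$$R_{12}(\Delta\otimes \mathrm{id})(R)=R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}=R_{23}(\mathrm{id}\otimes\Delta)(R),$$
so $R$ is a twist. Since $(S\otimes S)(R)=R$, we have
$$Q=R^{(1)}S(R^{(2)})=S(R^{(1)})S^2(R^{(2)})=S(\mathbf u).$$
Therefore $Q\,S(Q)^{-1}=S(\mathbf u)\mathbf u^{-1}=\ell^{-1}$, and (2) applies. ∎

### 6.2. The Hopf algebra $D$

Put $M=2k$, and let $q$ be a primitive $M$-th root of unity. Let $\Gamma=(\mathbb Z/M)^2$, with standard generators $g_1,g_2$. Define characters of $\Gamma$ by
$$\chi_1(g_1)=\chi_2(g_2)=-1,\qquad \chi_2(g_1)=q,\qquad\chi_1(g_2)=1 .$$
Let $V$ be the Yetter–Drinfeld module over $\Gamma$ with basis $x_1,x_2$, where $x_i$ has degree $g_i$ and character $\chi_i$.

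The Nichols algebra $\mathfrak B(V)$ is of super type $A_2$, with both vertices odd. Its root vectors have degrees $(1,0)$, $(1,1)$, $(0,1)$ and heights $2$, $M$, $2$ (see [He, AA]). Its Hilbert series is therefore
$$h(t_1,t_2)=(1+t_1)(1+t_2)\sum_{j=0}^{M-1}(t_1t_2)^j .$$

Let $L=\mathfrak B(V)\#\mathbb C\Gamma$, so that
$$\Delta(x_i)=x_i\otimes1+g_i\otimes x_i,\qquad gx_ig^{-1}=\chi_i(g)x_i\quad(g\in\Gamma).$$
Let $D=L^*\otimes L$ be its Drinfeld double. Then $\dim L=4M^3$ and $\dim D=16M^6$.

For $s=(s_1,s_2)\in(\mathbb C^\times)^2$, let $\varphi_s$ be the Hopf automorphism of $L$ that fixes $\Gamma$ and multiplies $x_i$ by $s_i$. Extend it to $D$ by letting it act on $L^*$ as its inverse transpose. Then $\varphi_s\varphi_{s'}=\varphi_{ss'}$, and
$$\operatorname{Tr}(\varphi_s|_D)=M^4\,h(s_1,s_2)\,h(s_1^{-1},s_2^{-1}). \tag{7}$$

We have $S^2(x_i)=g_i^{-1}x_ig_i=-x_i$. On $L^*\subseteq D$, the square of the antipode acts as the inverse transpose of $S^2|_L$. Hence
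$$S^2=\varphi_{(-1,-1)}\quad\text{on } D. \tag{8}$$

### 6.3. The twist

Let $E\subseteq L$ be the Hopf subalgebra generated by $\Gamma$ and $x_1$. Setting $x_2=0$ defines a Hopf projection $\pi\colon L\to E$. It follows that
$$A=\pi^*(E^*)\otimes E$$
is a Hopf subalgebra of $D$, isomorphic to the Drinfeld double of $E$. Let $J$ be its canonical $R$-matrix.

The algebra $E$ has basis $\{g,\ x_1g : g\in\Gamma\}$ and left integral $\sum_{g}g\,x_1$. Its distinguished grouplike elements are $g_1^{\pm1}\in E$ and $\chi_1^{\pm1}\in E^*$, where $\chi_1$ is extended by zero in positive degree. Thus $\ell=\chi_1^{\pm1}g_1^{\pm1}$.

In $D$, conjugation by a grouplike element of $L$ or of $L^*$ preserves both $L$ and $L^*$, and its two restrictions are inverse transposes of each other. Conjugation by $g_1$ multiplies $x_i$ by $\chi_i(g_1)$. Conjugation by $\chi_1$ multiplies $x_i$ by $\chi_1(g_i)^{\pm1}$. Both fix $\Gamma$. Therefore
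$$\operatorname{Ad}(g_1)=\varphi_{(-1,q)},\qquad \operatorname{Ad}(\chi_1)=\varphi_{(-1,1)},\qquad \operatorname{Ad}(\ell^{-1})=\varphi_{(1,p)},$$
where $p$ is $q$ or $q^{-1}$. By Lemma 12 and (8),
$$S_J^2=\varphi_{(-1,-p)}. \tag{9}$$

By (8), $S^2$ has order $2$. By (9), the order of $S_J^2$ is the least common multiple of $2$ and the order of $-p$. This equals $M$, because $p$ has even order $M$. Since $D$ is not commutative, no odd power of $S$ or of $S_J$ is the identity. So $S$ has order $4$ and $S_J$ has order $2M=4k$.

Finally, $S^{4n}=\mathrm{id}$ and $S_J^{4n}=\varphi_{(1,p^{2n})}$. If $k$ does not divide $n$, then $p^{2n}$ is an $M$-th root of unity different from $1$. Hence $h(1,p^{2n})=0$, and (7) gives $\operatorname{Tr}(S_J^{4n})=0$. ∎
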